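# The 3-primary Kervaire invariant problem above dimension 322

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Ullman's paper [U] develops the slice filtration, which Hill, Hopkins and Ravenel used to solve the Kervaire invariant problem at the prime 2. At an odd prime $p$, the problem asks which of the classes
$$b_j\in \mathrm{Ext}_{\mathcal A}^{2,\,2(p-1)p^{j+1}}(\mathbb F_p,\mathbb F_p)$$
survive the Adams spectral sequence. The best previous results known to me are these.

* For $p=2$, the analogous class $h_j^2$ does not survive for $j\ge7$ [HHR1]. The last remaining class $h_6^2$ survives [LWX].
* For odd $p$, $b_0$ survives and $b_1$ does not (Toda [T]).
* For $p\ge5$, no $b_j$ with $j\ge1$ survives (Ravenel [R1]).
* For $p=3$, Ravenel's argument fails, and $b_2$ does survive [R2]. To my knowledge every case $j\ge3$ was open, as was the question whether only finitely many $b_j$ survive.

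**Main Theorem.** *At the prime 3, the class $b_j$ is not a permanent cycle for any $j\ge4$. Hence 3-primary elements of Kervaire invariant one exist only in stems $10$, $106$, and possibly $322$.*

I do not decide the remaining case $j=3$.

**Credit.** Hill, Hopkins and Ravenel proposed attacking the problem with the group $C_9$ at height 6 [HHR2]. The scheme of detection, periodicity and gap is theirs, as is the detection argument of §7. They also predicted the period and announced descriptions like Proposition 3.3 and Theorem 4.5. Their program required an odd-primary analogue of Real bordism with known slices; see [HSW, HKSZ] for work in that direction. No such spectrum, and no unpublished result, is used here. Attributions and references are from memory.

**Method.** We work directly with a Morava $E$-theory $E$. By the Hill–Yarnall description of Ullman's filtration [HY], the geometric fixed points of the regular $C_3$-slice covers of the cofree spectrum on $E$ are connective covers of the spectra $T^t=(\tau_{\ge t}E)^{tC_3}$. This motivates the following steps.

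1. A residue calculation linearizes the action on $E_*$ and produces permanent cycles (§3).
2. These cycles and the Tate-valued Frobenius force all differentials for $T$. This reveals a vanishing strip just below the slice line (§4).
3. Truncating along the strip preserves the multiplication. A second Tate construction then determines which multiples of the rotation representation of $C_9/C_3$ are $E$-orientable (§5).
4. This yields both periodicity and a gap theorem (§6).

## 2. Notation and standard tools

Let $\zeta$ be a primitive ninth root of unity, $A=\mathbb Z_3[\zeta]$ and $\varpi=\zeta-1$. Give $\varpi$ valuation 1, so that 3 has valuation 6. The formal $A$-module with logarithm $\sum x^{3^i}/\varpi^i$ reduces to a formal group $\Gamma$ of height 6 over $\mathbb F_3$. If $a\in A$ has valuation $r$, then $[a]_\Gamma(x)$ has order $3^r$.

Let $E$ be the Morava $E$-theory of $(\mathbb F_3,\Gamma)$, and put $e=\tau_{\ge0}E$. By Goerss–Hopkins–Miller [GH], the group $\langle\zeta\rangle\times\{\pm1\}$ acts on $E$ by $E_\infty$-maps. The element $-1$ acts on $E_{2k}$ by $(-1)^k$. Write
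$$G=\langle\zeta\rangle=\langle\gamma\rangle,\qquad g=\gamma^3,\qquad C=\langle g\rangle,\qquad Q=G/C .$$
All equivariant spectra are Borel equivariant.

Fix a 3-typical orientation of $e$. The maximal homogeneous ideal of $E_*$ is $\mathfrak m=(3,v_1,\dots,v_5)$, and $E_0$ is a power series ring over $\mathbb Z_3$ in five variables. The formal $A$-module is classified by a local $G$-equivariant homomorphism
$$\phi:E_*\to A[w^{\pm1}],\qquad |w|=2.$$
Here $G$ acts trivially on $A$, and we choose the generator $\gamma$ so that $\gamma w=\zeta w$. The logarithm shows that $\phi(v_1)$ and $\phi(v_2)$ have valuations 5 and 4.

Let $\lambda$ be a faithful complex character of $G$, and put $\mu=\lambda^{\otimes3}$ and $\kappa=c_1(\lambda)$. Then $H^2(G;A)=(A/9)\kappa$ and $c_1(\mu)=3\kappa$. A module over a finite group is called *acyclic* if its Tate cohomology vanishes.

We use the following standard facts.

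**(F1) Tate constructions** [NS, §§I.2–I.3]. These are exact and lax symmetric monoidal. Let $H$ have order 3. Then $(S^V\otimes X)^{tH}\simeq\Sigma^{\dim V^H}X^{tH}$ for virtual representations $V$. If $X$ is bounded below with acyclic homotopy groups, then $X^{tH}=0$. For a bounded below $G$-spectrum $X$, the Tate orbit lemma gives $(X_{hC})^{hQ}\simeq X_{hG}$.

**(F2) Filtered spectra.** A tower $\cdots\to X^{t+1}\to X^t\to\cdots$ with limit zero has a spectral sequence with first page $\pi_n\mathrm{gr}^tX$. We call $n$ the *stem*. The differential $\partial_m$ goes from bidegree $(n,t)$ to $(n-1,t+m)$. Pairings of filtered spectra give the Leibniz rule. We count boundaries among the permanent cycles.

If an element of $\pi_nX^t$ dies in $\pi_nX^{t-m}$, its leading term is zero on the page following $\partial_m$.

Suppose the differentials have bounded length. Then $\pi_nX^t$ has a complete separated filtration indexed by $t'\ge t$. Its $t'$-th quotient consists of the permanent cycles in bidegree $(n,t')$ modulo the boundaries of the $\partial_m$ with $m\le t'-t$. In particular, permanent cycles lift to homotopy classes.

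**(F3) Norms and Frobenius.** Let $R^\bullet$ be a filtered $E_\infty$-ring with an action of a group $H$ of order 3, and let $\rho$ be the real regular representation. A class $y\in\pi_nR^t$ has an equivariant norm
$$N(y):S^{n\rho}\to(R^t)^{\otimes H}\to R^{3t},$$
whose underlying class is the product of the conjugates of $y$. Applying the Tate construction gives $\mathrm{Fr}(y)\in\pi_n(R^{3t})^{tH}$. These operations are multiplicative, up to Koszul signs, and compatible with lowering $t$.

For $t=0$, or for an unfiltered ring $R$, the operation is induced by the natural ring map
$$\mathrm{Fr}:R\to(R^{\otimes H})^{tH}\to R^{tH},$$
whose first arrow is the Tate diagonal [NS, §§III.1, III.3]. Each $\delta\in H$ acts on $R^{tH}$ by a map homotopic to the identity. Naturality therefore gives $\mathrm{Fr}\circ\delta\simeq\mathrm{Fr}$.

**(F4) Comparison** [HHR1, §11]. The unit induces a map from the Adams–Novikov spectral sequence to the homotopy fixed point spectral sequence of $E$. On $E_2$-terms it comes from a map of Hopf algebroids $(BP_*,BP_*BP)\to(E_*,\mathrm{Map}(G,E_*))$. Up to sign, this sends $t_1$ to the function $\delta\mapsto(\delta v_1-v_1)/3$.

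## 3. The action on the coefficients

**Lemma 3.1.** *There is a unit $z\in E_{-2}$ whose transfer in $\pi_{-2}E^{hC}$ is zero.*

*Proof.* Let the circle $\mathbb T$ act trivially on $E$, and choose a coordinate $s$, so that $\pi_0E^{h\mathbb T}=E_0[[s]]$. Put $\mathcal K=L_{K(6)}E^{t\mathbb T}$. The generators of $\mathfrak m$ form a regular sequence on $E_*((s))$, so $\pi_*\mathcal K=E_*((s))^\wedge_{\mathfrak m}$ [HS].

Since $E$ is $K(6)$-local, the composite $E^{t\mathbb T}\to\Sigma^2E_{h\mathbb T}\to\Sigma^2E$ extends to an equivariant $E$-linear map
$$\mathrm{Res}:\mathcal K\to\Sigma^2E.$$
It is equivariantly null on $E^{h\mathbb T}$. It sends $s^{-1}$, which corresponds to the bottom cell of $\mathbb{CP}^\infty_+$, to a unit.

Put $s_i=g^is$ for $i=0,1,2$. Modulo $\mathfrak m$, each difference $s_i-s_j$ with $i\neq j$ has order 27, because $\zeta^3-1$ has valuation 3. These differences are therefore units of $\pi_0\mathcal K$. Define
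$$\varphi=\frac{s_0^2\,(s_0s_1s_2)^{17}}{(s_0-s_1)(s_0-s_2)},\qquad z=\mathrm{Res}(\varphi).$$
Modulo $\mathfrak m$, the order of $\varphi$ is $2+51-54=-1$. Hence $z$ is a unit.

The Lagrange identity
$$\sum_{i=0}^2\frac{s_i^2}{\prod_{j\ne i}(s_i-s_j)}=1$$
shows that 1 is a trace in $\pi_0\mathcal K$. Thus $\pi_*\mathcal K$ is acyclic and $\pi_0(\mathcal K^{hC})=(\pi_0\mathcal K)^C$. The same identity shows that the trace of $\varphi$ is $(s_0s_1s_2)^{17}$.

So the transfer of $\varphi$ in $\pi_0(\mathcal K^{hC})$ is the image of $N(s)^{17}\in\pi_0(E^{h\mathbb T})^{hC}$. It is therefore killed by $\mathrm{Res}$. Transfer commutes with $\mathrm{Res}$, which proves the lemma. ∎

Let $x\in\tilde e^2(\mathbb{CP}^\infty)$ be the orientation. For $\delta\in G$ write
$$\delta x=\sigma_\delta(x)=x+\sum_{i\ge1}a_i(\delta)x^{i+1},\qquad a_i(\delta)\in E_{2i}.$$

**Lemma 3.2.**

*(a) If $f:e\to R$ is a map of homotopy commutative ring spectra with $f\delta\simeq f$, then $f_*a_i(\delta)=0$ for all $i\geq 1$.*

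*(b) Let $(\delta,q)$ be $(\gamma,3)$ or $(g,27)$. Let $I\subseteq\mathfrak m$ be a homogeneous $G$-stable ideal containing 3, such that $\delta$ acts trivially on $E_*/I$. Then the order of $\sigma_\delta(x)-x$ modulo $I$ is a power of 3 between 3 and $q$. It equals $q$ if and only if $I=\mathfrak m$.*

*Proof.* (a) The class $f(x)$ is an orientation of $R$, and $f(x)=f(\delta x)$. Compare coefficients.

(b) Over $E_*/I$, the series $\sigma_\delta$ is a strict automorphism of the formal group law. Put $\psi=\sigma_\delta-1$ in the endomorphism ring. It has the same leading term as $\sigma_\delta(x)-x$. The order of a nonzero endomorphism in characteristic 3 is a power of 3. Here that order exceeds 1, and it is $q$ modulo $\mathfrak m$.

By rigidity, reduction modulo $\mathfrak m$ is injective on endomorphisms. So $\sigma_\delta$ satisfies the cyclotomic equation of $\delta$. Hence 3 is a multiple of $\psi^6$ if $\delta=\gamma$, and of $\psi^2$ if $\delta=g$. If $\psi$ has order $q$, it follows that $[3](x)$ is divisible by $x^{3^6}$. Then $v_1,\dots,v_5\in I$. ∎

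Put $z_i=\gamma^iz$ for $i\in\mathbb Z/9$. By Lemma 3.1 there is an equivariant map to $E_*$ from the graded ring
$$P=\mathbb Z_3[z_0^{\pm1},\dots,z_8^{\pm1}]/(z_i+z_{i+3}+z_{i+6}: i=0,1,2).$$
Let $S$ be the degree zero part of $P$, and let $\hat S$ be its completion at the maximal ideal generated by 3 and all $z_i/z_0-1$.

**Proposition 3.3.** *The map $P\otimes_S\hat S\to E_*$ is an isomorphism.*

*Proof.* Let $\mathfrak m_0=\mathfrak m\cap E_0$, and let $I\subseteq\mathfrak m_0$ be the $G$-stable ideal generated by 3 and the $z_i/z_0-1$. Suppose $I\ne\mathfrak m_0$. Then the $\mathbb F_3[G]$-module $\mathfrak m_0/(I+\mathfrak m_0^2)$ is nonzero, so it has a trivial one-dimensional quotient $\mathfrak m_0/I'$.

The group $G$ acts trivially on $E_0/I'=\mathbb F_3\oplus\mathfrak m_0/I'$, and it fixes $z$ modulo $I'$. This contradicts Lemma 3.2(b) for $\gamma$.

Thus $\hat S\to E_0$ is surjective. Both are power series rings over $\mathbb Z_3$ in five variables, so it is an isomorphism. ∎

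## 4. The Tate spectral sequence for $C$

Consider the filtered $E_\infty$-ring with $Q$-action
$$T^t=(\tau_{\ge t}E)^{tC},\qquad \pi_n\mathrm{gr}^tT=\hat H^{t-n}(C;E_t).$$
Define the **weight** of bidegree $(n,t)$ to be $3n-t$. The differential $\partial_m$ lowers weight by $m+3$. It commutes with the action of $-1$, so it vanishes unless $4\mid m$.

For $i\in\mathbb Z/3$ we have the following classes.

| class | bidegree $(n,t)$ | weight |
|---|---|---|
| $u=(\mathrm{res}_C\,\kappa)^{-1}$ | $(2,0)$ | $6$ |
| $h_i=[z_i]\in\hat H^{-1}(C;E_{-2})$ | $(-1,-2)$ | $-1$ |
| $\nu_i=-u^2z_iz_{i+3}z_{i+6}$ | $(-2,-6)$ | $0$ |

The group $Q$ fixes $u$ and cyclically permutes the $h_i$ and the $\nu_i$. Put
$$\mathcal O=\mathbb F_3[[\nu_1/\nu_0-1,\ \nu_2/\nu_0-1]][\nu_0^{\pm1}].$$
Let $\mathfrak n$ be its maximal homogeneous ideal, and let $\mathcal O(d)$ be its part of degree $d$ in the $\nu_i$.

**Lemma 4.1.** *The first page is $\Lambda_{\mathcal O}(h_0,h_1,h_2)[u^{\pm1}]$.*

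*Proof.* The ring $\mathbb Z_3[z_0^{\pm1},\dots,z_8^{\pm1}]$ is a permutation module on monomials. Its Tate cohomology is $\mathbb F_3[u^{\pm1},\nu_0^{\pm1},\nu_1^{\pm1},\nu_2^{\pm1}]$.

Divide successively by the regular sequence $z_i+z_{i+3}+z_{i+6}$. Each of these elements is a trace, so it acts as zero on Tate cohomology. The corresponding connecting homomorphism sends $h_i$ to 1. At each step, therefore, the new cohomology is free over the old on $1,h_i$. Graded commutativity gives $h_i^2=0$. This computes $\hat H^*(C;P)$.

The ring $S$ is finite over the Noetherian ring $S^G$. Our maximal ideal of $S$ is $G$-stable, so it is the only prime above its contraction to $S^G$. Completion is therefore the flat base change $S^G\to\widehat{S^G}$, which commutes with Tate cohomology. On $\hat H^0(C;S)$ it is completion at $(\nu_1/\nu_0-1,\nu_2/\nu_0-1)$. Now apply Proposition 3.3. ∎

A class with $u$-exponent $a$ and exterior degree $k\in\{0,1,2,3\}$ has weight $6a-k$. So the weight determines both $a$ and $k$.

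**Lemma 4.2.**

*(a) In each bidegree, the quotient of the first page by the subspace*
$$\mathbb F_3[u^{\pm1},(\nu_0\nu_1\nu_2)^{\pm1}]\{1,h_0h_1h_2\}$$
*is $Q$-acyclic.*

*(b) If $I\subsetneq\mathfrak n$ is a homogeneous $Q$-stable ideal, then every invariant homogeneous unit of $\mathcal O/I$ has stem divisible by 6.*

*Proof.* (a) The parts of exterior degree 1 and 2 are induced modules. Before completion, $\mathcal O(d)$ is a permutation module on Laurent monomials, and only the powers of $\nu_0\nu_1\nu_2$ are fixed. So it is acyclic if $3\nmid d$. If $3\mid d$, it is the direct sum of the fixed line and the kernel of evaluation at $\nu_i=1$, and this kernel is acyclic. The flat base change above preserves these statements.

(b) Let $M\neq 0$ be the cotangent space of the degree zero part of $\mathcal O/I$. As a $Q$-module it is generated by $\epsilon=\nu_1/\nu_0-1$. Since $Q$ is a 3-group, $\epsilon$ is nonzero in the coinvariants $M_Q$.

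Suppose $c\nu_0^d$ is invariant, where $c$ is a unit of degree zero. Then $(1+\epsilon)^d\gamma c=c$, which gives $d\epsilon=0$ in $M_Q$. Hence $3\mid d$. ∎

**Lemma 4.3.** *All of $\Lambda_{\mathcal O}(h_0,h_1,h_2)$ consists of permanent cycles. There are $f_1,f_2,f_3\in\mathcal O$, of stems $4,16,52$, such that:*

1. *$\mathfrak n=(f_1,f_2)$, and $f_3$ is a unit;*
2. *$f_1$ is $Q$-invariant, and $f_2$ is $Q$-invariant modulo $f_1$;*
3. *$f_1,f_2,f_3$ are zero on the pages following $\partial_{12},\partial_{48},\partial_{156}$ respectively.*

*Proof.* Consider the exact sequence
$$\pi_{-1}T^{-2}\to\pi_{-2}(\tau_{\ge-2}E)_{hC}=(E_{-2})_C\xrightarrow{\ \mathrm{tr}\ }\pi_{-2}E^{hC}.$$
By Lemma 3.1, $[z]$ lifts to a class $\tilde h\in\pi_{-1}T^{-2}$, whose leading term is $h_0$. So $h_0$ and its conjugates are permanent cycles.

For $y\in E_{2k}$, (F3) gives $\mathrm{Fr}(y)\in\pi_{2k}T^{6k}$. Its leading term is
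$$\bar F(y)=(-u^{-2})^k\,y\cdot gy\cdot g^2y,$$
because $-u^{-2}$ is the Euler class of the reduced complex regular representation of $C$. The norm is additive modulo traces. So $\bar F$ is a ring homomorphism, and it kills the ideal $J$ generated by all $gy-y$.

Since $3z\equiv z+gz+g^2z=0$ modulo $J$, we have $3\in J$. By Proposition 3.3, $E_*/J$ is a quotient of $\mathbb F_3[[z_1/z_0-1,z_2/z_0-1]][z_0^{\pm1}]$. As $\bar F(z_i)=\nu_i$, we obtain a $Q$-equivariant isomorphism $\bar F:E_*/J\cong\mathcal O$. Hence $\mathcal O$ consists of permanent cycles.

Set $f_i=\bar F(a_{3^i-1}(g))$. By Lemma 3.2(b) with $I=\mathfrak m$, the elements $a_2(g)$ and $a_8(g)$ lie in $\mathfrak m$, and $a_{26}(g)$ is a unit. The same lemma then gives $J+(a_2(g),a_8(g))=\mathfrak m$. This proves (1).

The identity $g\gamma x=\gamma gx$ shows that, modulo $J$, applying $\gamma$ to the coefficients of $\sigma_g$ conjugates $\sigma_g$ by the strict series $\sigma_\gamma$. Such conjugation preserves the leading coefficient of $\sigma_g(x)-x$. This coefficient is $a_2(g)$ modulo $J$, and it is $a_8(g)$ modulo $J+(a_2(g))$. This proves (2).

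By (F3) and Lemma 3.2(a), the ring map $\mathrm{Fr}:e\to T^0$ kills every $a_i(g)$. So our lifts of $f_1,f_2,f_3$, which lie in $T^{12},T^{48},T^{156}$, die in $T^0$. Now (F2) gives (3). ∎

Let $V=\mathcal O\{h_0,h_1,h_2\}$.

**Lemma 4.4.** *The class $\eta_1=\partial_4u$ lies in $V\setminus\mathfrak nV$.*

*Proof.* It has weight $-1$, so it lies in $V$.

The first $k$-invariant of the 3-local sphere is $P^1$, with $\pi_3$ generated by $\alpha_1$, and $P^1(u^{-1})=u^{-3}$. Map the Postnikov tower of the sphere to that of $e^{h\{\pm1\}}$, the summand of $e$ with homotopy in degrees divisible by 4. This gives the usual differential
$$\partial_4(u^{-1})=\pm\alpha u^{-3},$$
where $\alpha\in H^1(C;E_4)$ is the image of $\alpha_1=[t_1]$. Hence $\eta_1=\pm\alpha u^{-1}$.

Apply $\phi$. The odd Tate cohomology groups of $Aw^2$ are $A/\varpi^3$. By (F4), $\phi(\alpha)$ is represented by $\pm(\zeta^6-1)\phi(v_1)/3$. This has valuation $3+5-6=2$, so $\phi(\eta_1)\ne0$.

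On the other hand, $\mathfrak n$ is generated by the $\bar F(y)$ with $y\in\mathfrak m_0$, and $\phi\bar F(y)=\phi(y)^3$ is divisible by $\varpi^3$. So $\phi$ kills $\mathfrak nV$ in this bidegree. ∎

Put $\mathcal O_2=\mathcal O/f_1$, a graded discrete valuation ring with uniformizer $f_2$. Put $\mathcal O_3=\mathcal O/\mathfrak n$, a graded field. Write $\doteq$ for equality up to a unit.

**Theorem 4.5.** *The differentials are generated by*
$$\begin{aligned}
\partial_4u&=\eta_1,&\partial_8(u^2\eta_1)&\doteq f_1,\\
\partial_{16}u^3&=\eta_2,&\partial_{32}(u^6\eta_2)&\doteq f_2,\\
\partial_{52}u^9&=\eta_3,&\partial_{104}(u^{18}\eta_3)&\doteq f_3,
\end{aligned}$$
*where $\eta_1,\eta_2,\eta_3$ are represented by a basis of $V$. The differentials in row $i$ are linear over $u^{\pm3^i}$. The page following $\partial_{104}$ is zero.*

*Proof.* **First row.** By Lemmas 4.3 and 4.4, the homology of $\partial_4$ is
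$$\Lambda_{\mathcal O}(V/\eta_1)[u^{\pm3}]\{1,u^2\eta_1\}.$$
Its weights modulo 18 are $0,17,16,11,10,9$. So $\partial_8u^3$, which would have weight 7, is zero. Also $\partial_{12}$ cannot hit weight zero, since its source would have weight 15.

Thus $f_1$ is hit by $\partial_8$, and so it is divisible by $f'=\partial_8(u^2\eta_1)\in\mathcal O$. The element $f'$ is invariant of stem 4, so it is not a unit, by Lemma 4.2(b). Since $f_1$ is a regular parameter, $f'\doteq f_1$. The next page is
$$\Lambda_{\mathcal O_2}(V_2)[u^{\pm3}],$$
where $V_2=\mathcal O_2\otimes_{\mathcal O}(V/\eta_1)$ is free of rank two.

**Second row.** By parity, every further differential changes exterior degree by $\pm1$. Weights and the condition $4\mid m$ force $m\equiv16\pmod{36}$ if it raises exterior degree, and $m\equiv32\pmod{36}$ if it lowers it. By Lemma 4.3(3), $f_2$ must be hit by $\partial_{32}$.

Put $\eta_2=\partial_{16}u^3\in V_2$. If $\eta_2$ were zero, the page would be unchanged until $\partial_{32}$, which would then vanish on all algebra generators. So $\eta_2\ne0$. Write $\eta_2=c\xi$, where $\xi$ is part of a homogeneous basis of $V_2$.

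On the page of $\partial_{32}$, the parts of weights $35$, $0$ and $-1$ are respectively
$$\mathcal O_2\{u^6\xi\},\qquad\mathcal O_2,\qquad V_2/\mathcal O_2\eta_2.$$
Put $f''=\partial_{32}(u^6\xi)$. Then $f''\mid f_2$. Applying $\partial_{32}$ to the relation $(u^6\xi)\xi=0$ gives $f''\xi\in\mathcal O_2\eta_2$, so $c\mid f''$. Hence the valuation $r$ of $cf''$ is 0, 1 or 2.

Now $cf''=\partial_{32}(u^6\eta_2)$ is $Q$-invariant of stem 16. Therefore $cf''/f_2^r$ is an invariant unit of stem $16(1-r)$. Lemma 4.2(b) forces $r=1$. So $c$ is a unit and $f''\doteq f_2$.

Since $\partial_{32}$ lowers exterior degree, it vanishes on $u^{\pm 9}$. The next page is
$$\Lambda_{\mathcal O_3}(V_3)[u^{\pm9}],$$
where $V_3=\mathcal O_3\otimes_{\mathcal O_2}(V_2/\eta_2)$ has rank one.

**Third row.** Weights now force $m\equiv52\pmod{108}$ for differentials raising exterior degree, and $m\equiv104\pmod{108}$ for those lowering it. By Lemma 4.3(3), the unit $f_3$ is hit by $\partial_{104}$. As before, this forces $\eta_3=\partial_{52}u^9\ne0$.

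The homology of $\partial_{52}$ is $\mathcal O_3[u^{\pm27}]\{1,u^{18}\eta_3\}$. Here $\partial_{104}$ vanishes on $u^{\pm27}$ and sends $u^{18}\eta_3$ to a unit. ∎

**Corollary 4.6 (vanishing strip).** *We have $\pi_nT^t=0$ whenever $-9\le3n-t\le-4$. In particular $\pi_{-2}T^0=0$. Moreover, $\pi_{-1}T^0\cong\pi_{-1}\mathrm{gr}^0T$, and this $Q$-module is acyclic.*

*Proof.* No nonzero differential goes from a nonnegative $u$-exponent to a negative one. Indeed, with $U=u^{3^{i-1}}$, the differentials in row $i$ are
$$U^a\xi\mapsto aU^{a-1}\eta_i\xi,\qquad U^{3a+2}\eta_i\xi\mapsto(\text{unit})\,U^{3a}f_i\xi,$$
where $\xi$ has $u$-exponent zero.

Suppose $\pi_nT^t\ne0$, and put $k=3n-t$. The final page is zero. So by (F2) there is a nonzero differential from some $(n+1,s)$ to some $(n,t')$ with $s<t\le t'$. Its source has weight at least $k+4$, and its target has weight at most $k$. If $-9\le k\le-4$, the source has nonnegative $u$-exponent and the target has negative $u$-exponent. This is impossible.

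It follows that $\pi_{-1}T^1=\pi_{-2}T^1=0$. Hence $\pi_{-1}T^0\cong\pi_{-1}\mathrm{gr}^0T=h_0h_1h_2\,\mathcal O(-1)$, which is acyclic by Lemma 4.2(a). ∎

## 5. The second Tate construction

Say that a filtered spectrum $X$ has *weight at least $k$* if $\pi_nX^t=0$ whenever $3n-t<k$. The inclusion of such objects has a right adjoint, given levelwise by $\tau_{\ge\lceil(t+k)/3\rceil}X^t$. These bounds add under tensor product, because $(X\otimes X')^t$ is a colimit of spectra $X^a\otimes X'^b$ with $a+b\ge t$. The same statements hold in the presence of a $Q$-action.

Define
$$Z^t=\tau_{\ge\lceil t/3\rceil-1}T^t,\qquad Y^t=(Z^t)^{tQ},\qquad B=\tau_{\ge0}T^0.$$
The connectivity of $Z^t$ tends to infinity, so $\lim_t Y^t=0$.

**Lemma 5.1.** *The filtered $Q$-spectrum $Z$ is a homotopy commutative and associative ring, and $Z\to T$ is a ring map. It identifies $\pi_*\mathrm{gr}\,Z$ with $\Lambda_{\mathcal O}(h_0,h_1,h_2)[u]$. Moreover,*
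$$Y^0\simeq B^{tQ},\qquad \mathrm{gr}^0Y\simeq(\tau_{\ge0}\mathrm{gr}^0T)^{tQ}.$$

*Proof.* By definition, $Z$ is the cover of $T$ of weight at least $-3$. By Corollary 4.6 it is also the cover of weight at least $-9$. The unit, $Z^{\otimes2}$ and $Z^{\otimes3}$ all have weight at least $-9$. So maps from them to $T$ lift uniquely to $Z$. This gives the ring structure and its identities.

The cofiber $T/Z$ has homotopy only in weights at most $-10$. Hence $\mathrm{gr}(T/Z)$ has homotopy only in weights at most $-6$, while $\mathrm{gr}\,Z$ has homotopy only in weights at least $-3$. The long exact sequence identifies $\pi_*\mathrm{gr}\,Z$ as claimed.

The last two equivalences follow from (F1), since $\pi_{-1}T^0\cong\pi_{-1}\mathrm{gr}^0T$ is acyclic. ∎

Let $K=\tau_{\ge0}(H\mathbb Z_3)^{tC}$, with its residual $Q$-action. Then $\pi_*K=\mathbb F_3[u]$. The ring map $K\to\mathrm{gr}^0T$ lifts uniquely to a ring map $K\to\mathrm{gr}^0Z$. The following computation is known [NS, §IV.4]; we include the short proof.

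**Lemma 5.2.** *We have $\pi_*K^{tQ}=\mathbb F_3[v^{\pm1}]$, where $v=c_1(\mu)^{-1}$ has degree 2.*

*Proof.* The Tate spectral sequence begins with $\mathbb F_3[v^{\pm1},u]\otimes\Lambda(\iota)$, where $\iota\in\hat H^{-3}(Q;\pi_0K)$. The classes $v^{\pm1}$ come from $(H\mathbb Z_3)^{tQ}$.

The class $\kappa$ is invertible in $((H\mathbb Z_3)^{tC})^{hQ}$, because its underlying class is. So $\kappa^{-1}\in\pi_2K^{hQ}$ lifts $u$. We have $c_1(\mu)\kappa^{-1}=3$, which is zero in the $(H\mathbb Z_3)^{tQ}$-algebra $K^{tQ}$. Hence $u$ is a boundary. The only possibility is $d_3\iota=\pm u$. ∎

**Proposition 5.3.** *The first page for $Y$ is*
$$\mathbb F_3[v^{\pm1},D^{\pm1}]\otimes\Lambda(\omega),$$
*where $v,D,\omega$ have bidegrees $(2,0)$, $(-2,-18)$, $(-1,-6)$. The class $v^m$ lifts to $\pi_{2m}Y^0$ if and only if $3\mid m$.*

*Proof.* Suppose $y\in\pi_nT^t$ has weight at least $-1$. Then $3n\ge t-1$, so its $Q$-norm $S^{n\rho}\to T^{3t}$ lifts uniquely to $Z^{3t}$. Applying $(-)^{tQ}$ gives a class $\mathrm{Fr}'(y)\in\pi_nY^{3t}$. By uniqueness of lifts, $\mathrm{Fr}'$ is compatible with lowering $t$ and is multiplicative wherever it is defined.

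Put $\tilde\nu=\mathrm{Fr}(z)$, an invertible lift of $\nu_0$. Let $D$ and $\omega$ be the leading terms of $\mathrm{Fr}'(\tilde\nu)$ and $\mathrm{Fr}'(\tilde h)$. Then $D^{\pm1}$ and $\omega$ are permanent cycles.

The norms of $\tilde\nu^d$ and $\tilde h\tilde\nu^d$ give $Q$-maps of the form $K\otimes S^{n\rho}\to\mathrm{gr}^{3t}Z$. On homotopy groups, these maps together form the inclusion
$$\mathbb F_3[u,(\nu_0\nu_1\nu_2)^{\pm1}]\{1,h_0h_1h_2\}\subset\pi_*\mathrm{gr}\,Z.$$
The quotient is acyclic by Lemma 4.2(a). So (F1) and Lemma 5.2 give the stated first page.

The element $a_2(\gamma)\in E_4$ is a unit, by Lemma 3.2(b). Therefore
$$\mathrm{Fr}'\,\mathrm{Fr}(a_2(\gamma))\in\pi_4Y^{36}$$
has an invertible leading term, which must be $\pm D^{-2}$. The image of this class in $\pi_4Y^0$ is the image of $a_2(\gamma)$ under the composite of Frobenius ring maps
$$e\to B\to B^{tQ}.$$
The first map commutes with $\gamma$ up to homotopy, and the second is $\gamma$-invariant by (F3). By Lemma 3.2(a), that image is zero. So $D^{-2}$ is hit by some $\partial_m$ with $m\le36$.

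A differential from even to odd stems has $m\equiv12\pmod{18}$. One from odd to even stems has $m\equiv6\pmod{18}$. So $D^{-2}$ is hit by $\partial_6$ or $\partial_{24}$. All differentials vanish until $v$ supports one. Hence $\partial_6=0$, and
$$\partial_{12}v=\pm\omega D^{-1}\ne0,$$
and $\partial_{24}$ hits a unit, after which the page is zero.

The Leibniz rule gives $\partial_{12}v^m\ne0$ when $3\nmid m$. When $3\mid m$, both $\partial_{12}$ and $\partial_{24}$ vanish on $v^m$, so it lifts by (F2). ∎

For $H\le G$, call $W\in RO(H)$ **orientable** if there is an $H$-map $S^W\to E$ whose underlying class is a unit. Equivalently, $S^W\otimes E\simeq E$ as equivariant $E$-modules. The orientable classes form a subgroup of $RO(H)$. Put $\bar\lambda=\lambda-2$ and $\bar\mu=\mu-2$.

**Theorem 5.4.** *The class $m\bar\mu\in RO(G)$ is orientable if and only if $3\mid m$.*

*Proof.* For a connective $G$-spectrum $X$, consider the natural composite
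$$\pi_0X^{hG}\to\pi_0(X^{tC})^{hQ}\cong\pi_0(\tau_{\ge0}X^{tC})^{hQ}\to\pi_0(\tau_{\ge0}X^{tC})^{tQ}.$$
Both arrows are surjective, because the corresponding maps of spectra have connective fibers. For the first arrow, this is the Tate orbit lemma.

Apply this to $L\otimes e\to L\otimes HE_0$, where $L=S^{m\bar\mu}$. Since $C$ acts trivially on $L$, (F1) and Lemma 5.1 give a commutative square
$$\begin{array}{ccc}
\pi_0(L\otimes e)^{hG}&\twoheadrightarrow&\pi_{2m}Y^0\\
\downarrow&&\downarrow\\
E_0^G&\twoheadrightarrow&\mathbb F_3\{v^m\}.
\end{array}$$
The left map takes the underlying class. The Thom isomorphism $L\otimes HE_0\simeq HE_0$ identifies the bottom map with the one for $m=0$, which is a unital ring homomorphism to $\mathbb F_3$. Its kernel is therefore the maximal ideal of the local ring $E_0^G$.

So the image of the left map contains a unit exactly when $v^m$ lifts. Since $\pi_0(L\otimes e)^{hG}=\pi_0(L\otimes E)^{hG}$, Proposition 5.3 completes the proof. ∎

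## 6. Periodicity and gap

**Theorem 6.1 (periodicity).** *There is a class $\Pi\in\pi_{486}E^{hG}$ whose underlying class is a unit.*

*Proof.* We first show that $27\bar\lambda$ is orientable over $C$. The map
$$\pi_0(S^{27\bar\lambda}\otimes e)^{hC}\to\pi_0(S^{27\bar\lambda}\otimes e)^{tC}=\pi_{54}T^0$$
is surjective by connectivity. By Theorem 4.5, $u^{27}$ lifts to its target. A preimage of that lift has an underlying class in the local ring $E_0^C$ which maps to $\pm1$ in the nonzero ring $\hat H^0(C;E_0)$. This class is therefore a unit.

Induction preserves orientability, since the multiplicative norm of a unit is a unit. Also $\lambda-\lambda^{\otimes k}$ is orientable when $3\nmid k$, using the equivariant map $S^\lambda\to S^{\lambda^{\otimes k}}$ of degree $k$. Modulo these differences,
$$\mathrm{Ind}_1^G(2)=18+2\bar\mu+6\bar\lambda,\qquad \mathrm{Ind}_C^G(27\bar\lambda)=81\bar\lambda-54\bar\mu.$$
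Both right-hand sides are therefore orientable. So is $3\bar\mu$, by Theorem 5.4. Finally,
$$486=27(18+2\bar\mu+6\bar\lambda)-2(81\bar\lambda-54\bar\mu)-54(3\bar\mu).\qquad∎$$

The equivariant map $e\to HE_0\to HA$ induces a homomorphism
$$\chi:\pi_{-2}e^{hG}\to H^2(G;A)=(A/9)\kappa.$$

**Theorem 6.2 (gap).** *The image of $\chi$ contains no class $3\varepsilon\kappa$ with $\varepsilon\in A^\times$.*

*Proof.* Since $e_{hC}$ is connective, $\pi_ne^{hC}=\pi_nT^0$ for $n<0$. So Corollary 4.6 gives
$$H^0(Q;\pi_{-2}e^{hC})=0,\qquad H^1(Q;\pi_{-1}e^{hC})=0.$$
Hence every $\theta\in\pi_{-2}(e^{hC})^{hQ}=\pi_{-2}e^{hG}$ restricts to zero on the 1-skeleton $S(\mu)$ of $EQ=S(\infty\mu)$.

By the cofiber sequence $S(\mu)_+\to S^0\to S^\mu$, the class $\theta$ factors equivariantly as
$$S^{-2}\to S^{\mu-2}\xrightarrow{\theta'}e.$$
Let $y\in E_0$ be the underlying class of $\theta'$. Then
$$\chi(\theta)=\pm\phi(y)c_1(\mu)=\pm3\phi(y)\kappa.$$
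If this equals $3\varepsilon\kappa$, then $\phi(y)\equiv\pm\varepsilon\pmod 3$. Since $\phi$ is local, $y$ is a unit. So $\bar\mu$ is orientable, contradicting Theorem 5.4. ∎

## 7. Detection and proof of the Main Theorem

Fix $j\ge1$ and put $d=4\cdot3^{j+1}$. The group $G$ acts trivially on $Aw^{d/2}$, which we identify with $A$.

We use the calculation of the Adams–Novikov 2-line by Miller, Ravenel and Wilson [MRW, Theorem 2.6]; see also [R1]. In this degree it says that $\mathrm{Ext}^{2,d}_{BP_*BP}(BP_*,BP_*)$ is an $\mathbb F_3$-vector space spanned by the classes
$$\beta_{sm/m},\qquad m=3^{j-2i},\quad s=\frac{3^{2i+1}+1}{4},\quad 0\le2i\le j.$$
Here $\beta_{sm/m}$ is the image of $v_2^{sm}\in\mathrm{Ext}^0(BP_*/(3,v_1^m))$ under the two connecting homomorphisms. (The generators in [MRW] have correction terms of lower pole order in $v_1$. This changes the basis unitriangularly.) Note that $s=1$ when $i=0$, and $s\ge7$ otherwise.

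**Proposition 7.1.** *Suppose $b_j$ detects an element $\theta\in\pi_{d-2}S_{(3)}$. Then $\theta$ has Adams–Novikov filtration 2, and its class maps to $3\varepsilon\kappa\in H^2(G;A)$ for some $\varepsilon\in A^\times$.*

*Proof.* We have $\eta_Rv_2\equiv v_2+v_1t_1^3-v_1^3t_1\pmod3$. So $\beta_{sm/m}$ is the Bockstein of the mod 3 cocycle
$$y_{s,m}=\frac{(v_2^m+v_1^mt_1^{3m}-v_1^{3m}t_1^m)^s-v_2^{sm}}{v_1^m}.$$

Suppose $s\ge7$. Then $y_{s,m}\in(v_1,v_2)^6BP_*BP$, which has two consequences.

* Its image as an $A$-valued cochain is divisible by 3, because $\phi(v_1)$ and $\phi(v_2)$ have valuation at least 4. So $\beta_{sm/m}$ maps to zero in $H^2(G;A)$.
* For the invariant ideal $I=(3,v_1,v_2,\dots)$, the coboundary of $y_{s,m}$ has coefficients in $I^6$. After division by 3 it has coefficients in $I^5$. So $\beta_{sm/m}$ maps to zero under the Thom reduction to the Adams $E_2$-term.

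Suppose $s=1$. Then $y_{1,m}=t_1^{3m}-v_1^{2m}t_1^m$. By (F4), the value of $t_1$ at $\gamma$ maps to $\pm(\zeta^2-1)\phi(v_1)/3$, which has valuation $1+5-6=0$. So $y_{1,m}$ maps to an $A$-module generator of $H^1(G;A/3)\cong A/3$.

Since $H^1(G;A)=0$, the Bockstein identifies this group with the 3-torsion in $(A/9)\kappa$. Thus $\beta_{3^j/3^j}$ maps to a unit multiple of $3\kappa$.

The Adams–Novikov 0-line and 1-line vanish in the positive even stem $d-2$. So $\theta$ has a class on the 2-line, and the Thom reduction of this class is $b_j$. By the second point above, the coefficient of $\beta_{3^j/3^j}$ in it is nonzero. The proposition follows. ∎

**Proof of the Main Theorem.** Let $j\ge4$. Then $486=2\cdot3^5$ divides $d=4\cdot3^{j+1}$.

Suppose $b_j$ is a permanent cycle. It cannot be a boundary, since it lies on the 2-line. So it detects some $\theta\in\pi_{d-2}S_{(3)}$.

By (F4) and Proposition 7.1, the image of $\theta$ in $\pi_{d-2}E^{hG}$ has filtration 2. It therefore lifts to $\pi_{d-2}(\tau_{\ge d}E)^{hG}$, and the leading term of this lift maps to a unit multiple of $3\kappa$ in $H^2(G;A)$.

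By Theorem 6.1, multiplication by $\Pi^{-d/486}$ is an equivariant equivalence $\Sigma^{-d}\tau_{\ge d}E\simeq e$. After applying $\phi$, it multiplies leading terms by a unit. We obtain an element of $\pi_{-2}e^{hG}$ whose image under $\chi$ is a unit multiple of $3\kappa$. This contradicts Theorem 6.2. ∎
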